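# Columnar valence-bond order in the SU(N) Heisenberg antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nearest-neighbor SU($N$) Heisenberg antiferromagnet on $\mathbb Z^d$, $d\ge2$, in the self-conjugate representation of Affleck and Marston. At $N=\infty$ every dimer covering of the lattice is a ground state. Read and Sachdev predicted in 1989 that, on the square lattice, the $1/N$ corrections select the columnar coverings. We prove this for all large even $N$ and every $d\ge2$, at zero and at sufficiently low temperature. The bond energies have long-range order, and at least $2d$ equilibrium states break the lattice symmetries. We also determine the ground-state energy per site up to an error that vanishes as $N\to\infty$. The proof combines chessboard estimates with a Gaussian calculation of zero-point energies, whose lower bound comes from an explicit sum of squares.

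## 1. Introduction

A quantum antiferromagnet may develop Néel order, or its spins may pair into singlets that arrange in a periodic pattern. The second possibility, a *valence-bond solid*, is a standard scenario for quantum magnets without magnetic order. Much of the theory behind it comes from replacing SU(2) by SU($N$) with $N$ large.

In the model of Affleck and Marston [1], the saddle points of lowest energy at $N=\infty$ include all dimer coverings, together with continuous families interpolating between them [2, 3]. Read and Sachdev [4] computed the first correction in $1/N$ and predicted that the dimers align in columns. Quantum Monte Carlo simulations on the square lattice find a dimerized ground state for $N\ge6$ [5].

On the rigorous side, Néel order is accessible through infrared bounds [6, 7], and a bootstrap proof for the square lattice was announced recently [8]. Spontaneous dimerization has been proved for SU($n$)- and O($n$)-invariant *chains* [9, 10, 11], where only two dimer coverings compete. In two dimensions, Giuliani and Lieb [12] proved columnar order in a quantum dimer model, in which the dimers and their attraction are part of the definition. We know of no earlier proof of spontaneous valence-bond order for a uniform nearest-neighbor Heisenberg interaction in dimension $d\ge2$.

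### 1.1. The model

Fix $d\ge2$ and let $N$ be even. Let $\mathbb T_L$ be the torus of side $L$, a multiple of 8, and put $V:=L^d$. Consider fermions $c_{x\alpha}$ with $x\in\mathbb T_L$ and *flavors* $\alpha=1,\dots,N$.

The spin space $\mathcal H$ is the subspace of Fock space on which $n_x:=\sum_\alpha c^\dagger_{x\alpha}c_{x\alpha}$ equals $N/2$ at every site. It is a tensor product of copies of $\bigwedge^{N/2}\mathbb C^N$, on which the operators $T_x^{\alpha\alpha'}:=c^\dagger_{x\alpha}c_{x\alpha'}-\frac12\delta_{\alpha\alpha'}$ generate SU($N$). The Hamiltonian is

$$H:=\frac1N\sum_{\langle x,y\rangle}\sum_{\alpha,\alpha'}T_x^{\alpha\alpha'}T_y^{\alpha'\alpha}.\tag{1.1}$$

For $N=2$ this is the spin-½ Heisenberg antiferromagnet.

We will work with the Fock-space operators

$$X_{xy}:=\frac1N\sum_\alpha[c^\dagger_{x\alpha},c_{y\alpha}].$$

They are bounded uniformly in $N$, satisfy $X_{xy}^\dagger=X_{yx}$, and obey

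$$[X_{xy},X_{uv}]=\frac2N\bigl(\delta_{yu}X_{xv}-\delta_{xv}X_{uy}\bigr).\tag{1.2}$$

For a bond $e=\{x,y\}$, the operators $\frac N2X_{xy}$ and $\frac N2X_{yx}$ are the ladder operators of an $\mathfrak{su}(2)$ algebra. Its third component $(n_x-n_y)/2$ vanishes on $\mathcal H$. If $J_e\in\{0,\dots,N/2\}$ denotes its total spin, then on $\mathcal H$

$$w_e:=X_{xy}X_{yx}=\frac{4J_e(J_e+1)}{N^2},\qquad H=\sum_e\Bigl(\frac14-\frac N4\,w_e\Bigr).\tag{1.3}$$

The second identity follows by reordering the fermions in (1.1). Thus $0\le w_e\le1+2/N$, and the maximum is attained when the two spins form a singlet.

The phase rotations $c_{x\alpha}\mapsto e^{i\theta_x}c_{x\alpha}$ are local symmetries. They force $X_{xy}$ to have zero mean, so order has to be sought in the invariant quantities $w_e$.

### 1.2. Goals and outline

Our goal is to prove the Read–Sachdev prediction. The strategy is the one Biskup and Kotecký [13] used for the plaquette orbital model, building on [14, 15]. One defines good and bad events through locally invariant observables, spreads a bad event over the torus by chessboard estimates, and shows by a Gaussian calculation that the result is costly.

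In [13] the selection is by thermal fluctuations, and quantum spins are reached through [16], which needs the spin to be large compared with $\beta^2$. That route is closed here, since the selection is by zero-point motion and we want to reach the ground state. We replace it by two estimates.

The first is a sharp lower bound on the zero-point energy. It is in the spirit of Melin's inequality [17], which underlies quantum selection in systems with finitely many degrees of freedom [18]. Our bound is an explicit sum of squares, valid in infinite volume, and needs no classification of the classical ground states. The second is a form of the exponential localization of Fröhlich and Lieb [19], which we prove with weights as in Agmon [20].

Section 2 states the results and Section 3 describes the limit $N\to\infty$. Section 4 contains the main estimates, Section 5 deduces the theorems, and Section 6 discusses what remains open.

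## 2. Rigorous results

### 2.1. Ground-state energy

Let $E_0$ be the lowest eigenvalue of $H$ on $\mathcal H$.

**Theorem 2.1.** *For every $d\ge2$,*

$$\lim_{N\to\infty}\ \limsup_{L\to\infty}\ \Bigl|\frac{E_0}V+\frac N8+\frac{d+1-\sqrt2}4\Bigr|=0.$$

All dimer coverings share the term $-N/8$. The constant term is the one that distinguishes them.

### 2.2. Columnar order

A *columnar covering* is a set of bonds $\{\{x,x+\hat e_i\}:x_i\equiv j\bmod 2\}$ with $i\in\{1,\dots,d\}$ and $j\in\{0,1\}$. There are $2d$ of them, and every bond lies in exactly one. We write $\langle\cdot\rangle$ for the Gibbs state on $\mathcal H$ at inverse temperature $\beta$, including its limit $\beta=\infty$.

**Theorem 2.2.** *Let $d\ge2$ and $\varepsilon>0$. There are $N_0$ and $C_0$ such that the following holds for all even $N\ge N_0$, all $L\ge L_0(N)$ and all $\beta\in[C_0N,\infty]$. Every bond satisfies $|\langle w_e\rangle-\frac1{2d}|\le\varepsilon$. Any two bonds $e,e'$, at whatever distance, satisfy*

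$$\Bigl|\langle w_ew_{e'}\rangle-\frac1{2d}\,\mathbf 1\{e,e'\text{ lie in the same columnar covering}\}\Bigr|\le\varepsilon.$$

In infinite volume this gives spontaneous symmetry breaking. By an *equilibrium state* we mean a KMS state if $\beta<\infty$ and a ground state if $\beta=\infty$.

**Theorem 2.3.** *Let $d\ge2$ and $\varepsilon>0$. There are $N_0$ and $C_0$ such that, for all even $N\ge N_0$, all $\beta\in[C_0N,\infty]$ and every columnar covering $M$, there is a periodic equilibrium state $\omega^M$ on $\mathbb Z^d$ with*

$$\omega^M(w_e)\ge1-\varepsilon\quad\text{for }e\in M,\qquad \omega^M(w_e)\le\varepsilon\quad\text{for }e\notin M.$$

For $\varepsilon<1/2$ these $2d$ states are distinct, and each breaks translation and rotation invariance.

## 3. Classical ground states

It is convenient to subtract the leading energy. With $\mathcal E_x:=N\bigl(1-\sum_{y\sim x}w_{\{x,y\}}\bigr)$ we have

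$$H=\Bigl(\frac d4-\frac N8\Bigr)V+\frac18\sum_x\mathcal E_x.\tag{3.1}$$

The value of $\mathcal E_x$ that corresponds to Theorem 2.1 is

$$e_\star:=-4d+2(\sqrt2-1).$$

We regard states on $\mathcal H$ as states on Fock space, and call a state *symmetric* if it is invariant under all symmetries of the torus. A *low-energy sequence* consists of symmetric states $\omega_N$ on $\mathcal H$, with $N\to\infty$ and $L=L_N\to\infty$, such that $\omega_N(\mathcal E_0)$ is bounded above.

Let $F$ be a polynomial in commuting variables $X_{xy}$, where $\overline{X_{xy}}=X_{yx}$. An *ordering* $\hat F$ is a polynomial in the operators $X_{xy}$, with coefficients independent of $N$, that reduces to $F$ when the variables commute.

**Lemma 3.1.**

1. *Let $m$ be a Hermitian matrix whose entries are polynomials in the $X_{xy}$, with $x,y$ in a fixed finite set. Suppose that $m\le\delta$ whenever $(X_{xy})$ is a Hermitian matrix of norm at most one. Then every self-adjoint ordering obeys $\hat m\le\delta+o(1)$ as $N\to\infty$.*
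2. *Every low-energy sequence has a subsequence along which $\omega_N(\hat F)\to\int F\,d\mu$ for all $F$. Here $\mu$ is a probability measure on Hermitian matrices indexed by $\mathbb Z^d$, invariant under the lattice symmetries. Almost surely,*

$$X_{xy}=0\ \text{ unless }x\sim y,\qquad\text{and}\qquad X^2=1.\tag{3.2}$$

*Proof.* Consider the $C^*$-algebra of bounded sequences of operators, modulo those that tend to zero in norm. By (1.2), the $X_{xy}$ generate a commutative subalgebra. We have

$$\sum_\alpha c^\dagger_{x\alpha}c_{y\alpha}=\frac N2(\delta_{xy}+X_{xy}),\qquad \sum_\alpha c_{y\alpha}c^\dagger_{x\alpha}=\frac N2(\delta_{xy}-X_{xy}).\tag{3.3}$$

Hence $\sum\bar\zeta_x(\delta_{xy}\pm X_{xy})\zeta_y\ge0$ for every finitely supported vector $\zeta$, and the joint spectrum consists of Hermitian contractions. Gelfand's theorem gives (1). The Riesz theorem and a diagonal argument give $\mu$.

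For a contraction, $\sum_y|X_{xy}|^2\le1$. The bound on $\omega_N(\mathcal E_0)$ shows that $\sum_{y\sim x}|X_{xy}|^2$ has mean at least one under $\mu$. So this sum equals one almost surely, and the other entries vanish. Finally, $1-X^2$ is nonnegative with zero diagonal, so it is zero. ∎

Under $\mu$ we write $w_e=|X_{xy}|^2$ as well. Every dimer covering, with arbitrary phases, solves (3.2). So does the matrix obtained by replacing two parallel dimers with amplitudes $\cos\theta$ and $\sin\theta$ on the two pairs of opposite sides of their plaquette, with one sign reversed. This is the degeneracy that has to be lifted.

## 4. Technical ingredients

### 4.1. Chessboard estimates

Fix a columnar covering $M$ in the first direction and call its bonds *cells*. The cells form a torus of dimensions $\frac L2\times L\times\dots\times L$. A *block* is a pair of neighboring cells. According to their direction and parity, the blocks fall into $2d$ *tilings*, each of which partitions $\mathbb T_L$ into $V/4$ congruent boxes.

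The projections $\sigma_e:=\mathbf 1\{w_e>1/2\}$, $e\in M$, commute, so the Gibbs state makes them a classical random field. A block $\{e,e'\}$ is *bad* if $\sigma_e\ne\sigma_{e'}$, and $\mathcal B_{e,e'}$ denotes the corresponding projection. Put

$$\mathfrak p:=\max_{\text{tilings}}\Bigl\langle\prod_{\{e,e'\}\in\text{tiling}}\mathcal B_{e,e'}\Bigr\rangle^{4/V}.$$

**Lemma 4.1.** *For every $\beta\in[0,\infty]$, the probability that $n$ given blocks of one tiling are all bad is at most $\mathfrak p^n$.*

*Proof.* We use the quantum chessboard estimate [19, 21], which states the following. Suppose that, for every reflection $\theta$ in a plane between sites, $H=A+\theta A-\sum_kC_k\,\theta C_k$ with real matrices $A,C_k$ acting on one half of the torus. Consider a tiling by congruent boxes, with an even number of boxes in each direction, and a real operator $O_i$ in each box. Then

$$\Bigl|\Bigl\langle\prod_iO_i\Bigr\rangle\Bigr|\le\prod_i\langle O_i^{\rm all}\rangle^{1/\#\text{boxes}},$$

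where $O_i^{\rm all}$ is the product of the reflected copies of $O_i$ in all boxes.

The particle–hole transformation preserves $\bigwedge^{N/2}\mathbb C^N$ and maps $T^{\alpha\alpha'}$ to $-T^{\alpha'\alpha}$. Apply it on the odd sublattice. Each term of (1.1) becomes $-\frac1N\sum T_x^{\alpha\alpha'}T_y^{\alpha\alpha'}$, and these matrices are real in the occupation basis. So $H$ has the required form.

Each $w_e$ becomes a real matrix that is symmetric in the two endpoints of $e$. The projections $\mathcal B_{e,e'}$ are therefore real, and the reflections map them to each other. The number of boxes in each direction is even because $8$ divides $L$. The case $\beta=\infty$ follows by taking a limit. ∎

### 4.2. Gaussian calculations

The two propositions below are matching bounds on the zero-point energy.

**Proposition 4.2.** *Let $\omega_N$ be a low-energy sequence with limit $\mu$, and let $e,e'$ be opposite sides of a plaquette. Then*

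$$\liminf_{N\to\infty}\omega_N(\mathcal E_0)\ge e_\star+4d(\sqrt2-1)\int\Bigl[(2d-3)\,w_e(1-w_e)+(d-1)(w_e-w_{e'})^2\Bigr]d\mu.\tag{4.1}$$

**Proposition 4.3.** *We have*

$$\limsup_{N\to\infty}\ \limsup_{L\to\infty}\Bigl(\frac{E_0}V-\frac d4+\frac N8\Bigr)\le\frac{e_\star}8.$$

We begin with the notation for Proposition 4.2. Let $I$ be the set of even sites of a large cube and $I'$ the set of their neighbors. Let $\Pi$ set to zero the entries of an $I\times I'$ matrix that do not correspond to bonds. Put

$$Z:=(X_{ab})_{a\in I,\,b\in I'},\qquad\chi:=\Pi Z,\qquad Y:=1-\chi\chi^\dagger,$$

$$K:=\{Z:\|Z\|\le1\},\qquad\mathcal G:=\{Z\in K:Z=\chi,\ Y=0\}.$$

By (3.2), $Z\in\mathcal G$ almost surely under $\mu$.

Matrices carry the *real* inner product $(u,v):=\operatorname{Re}\operatorname{Tr}u^\dagger v$ with norm $|\cdot|$, and $\operatorname{Tr}_{\mathbb R}$ is the trace of a real-linear map. On the range of $\Pi$ we define

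$$\mathcal Lu:=\tfrac12(u\chi^\dagger+\chi u^\dagger),\qquad Ru:=\Pi(\chi u^\dagger\chi).$$

The map $\mathcal L$ takes values in Hermitian matrices, and its adjoint is $\mathcal L^*y=\Pi(y\chi)$. The derivative of $Y$ with respect to $\chi$ is $-2\mathcal L$. The map $R$ is antilinear: $(Ru)_e=\sum_{e'}R_{ee'}\bar u_{e'}$, with the symmetric matrix

$$R_{(a,b),(a',b')}=\chi_{ab'}\chi_{a'b}.\tag{4.2}$$

Let $\mathcal A$ be the algebra of polynomials in $Z$ and $\bar Z$. For $F\in\mathcal A$ put $[F]_N:=N\omega_N(\hat F)$, using orderings in the operators $X_{ab}$ and $X_{ba}$.

By (1.2), two such orderings differ by $N^{-1}$ times a sum of monomials, each containing a factor $X_{zz'}$ with $z,z'$ of equal parity. These factors vanish $\mu$-almost surely. Hence **$[F]_N$ is independent of the ordering up to $o(1)$**. In particular, $[\operatorname{Tr}Y]_N=|I|\,\omega_N(\mathcal E_0)+o(1)$.

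**Lemma 4.4.** *Let $v=\Pi v$ be an $I\times I'$ matrix and $\tau$ a Hermitian $I\times I$ matrix, both with entries in the ideal of $\mathcal A$ generated by the entries of $Y$. Put*

$$\chi':=\chi+v,\qquad\Gamma:=1+\chi'\chi'^\dagger+Z\chi'^\dagger+\chi'Z^\dagger,$$

$$\mathcal R:=|v|^2-2\bigl(\tau,\,Y-2\mathcal Lv-vv^\dagger\bigr)+\operatorname{Tr}\tau^2\Gamma.\tag{4.3}$$

*Let $dv$ be the real derivative of $v$ with respect to the bond entries of $Z$. Then*

$$|I|\,\omega_N(\mathcal E_0)+[\mathcal R]_N\ge-4d|I|-\int\operatorname{Tr}_{\mathbb R}\bigl[(1-R)\,dv\bigr]d\mu-o(1).\tag{4.4}$$

*Proof.* Let $P:=1-\tau$ and $Q:=\chi'^\dagger(1+\tau)$. For $x\in I$ define

$$\psi_{x\alpha}:=\sum_{a\in I}c_{a\alpha}\hat P_{ax}-\sum_{b\in I'}c_{b\alpha}\hat Q_{bx},\qquad \tilde\psi_{x\alpha}:=\sum_{a\in I}c^\dagger_{a\alpha}(\hat P_{ax})^\dagger+\sum_{b\in I'}c^\dagger_{b\alpha}(\hat Q_{bx})^\dagger.$$

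We expand the inequality

$$\sum_{x,\alpha}\omega_N\bigl(\psi_{x\alpha}^\dagger\psi_{x\alpha}+\tilde\psi_{x\alpha}^\dagger\tilde\psi_{x\alpha}\bigr)\ge0\tag{4.5}$$

with the help of (3.3). The terms that contain no $X_{zz'}$ of equal parity add up to

$$\bigl[\operatorname{Tr}(P^\dagger P+Q^\dagger Q)-2\operatorname{Re}\operatorname{Tr}P^\dagger ZQ\bigr]_N+o(1).$$

The polynomial in brackets equals

$$\operatorname{Tr}\bigl[(1-\tau)^2+(1+\tau)^2\chi'\chi'^\dagger\bigr]-2\operatorname{Re}\operatorname{Tr}\bigl[(1-\tau^2)Z\chi'^\dagger\bigr]=\operatorname{Tr}Y+\mathcal R.$$

Here we used $\operatorname{Tr}Z\chi'^\dagger=\operatorname{Tr}\chi\chi'^\dagger$ and $1-\chi'\chi'^\dagger=Y-2\mathcal Lv-vv^\dagger$.

The remaining terms of (4.5) are the expectation of

$$\frac N2\sum_{x,b,b'}\Bigl((\hat Q_{bx})^\dagger X_{bb'}\hat Q_{b'x}-\hat Q_{b'x}X_{bb'}(\hat Q_{bx})^\dagger\Bigr)$$

and of the same expression with $P$ in place of $Q$. For $z,z'$ both in $I$ or both in $I'$, the commutator $\frac N2[X_{zz'},\cdot\,]$ induces a derivation $D_{zz'}$ of $\mathcal A$. It satisfies $\overline{D_{zz'}F}=-D_{z'z}\bar F$, and by (1.2)

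$$D_{bb'}Z_{ab''}=-\delta_{bb''}Z_{ab'},\qquad D_{bb'}\bar Z_{ab''}=\delta_{b'b''}\bar Z_{ab}.\tag{4.6}$$

Move $X_{bb'}$ to the right in both products. The leftover term $\frac N2[(\hat Q_{bx})^\dagger,\hat Q_{b'x}]X_{bb'}$ is a bounded operator times $X_{bb'}$, so its expectation tends to zero. The same applies to $P$. The remaining terms of (4.5) therefore converge to the $\mu$-integral of

$$2\operatorname{Re}\sum_{x,a,a'}\bar P_{ax}D_{aa'}P_{a'x}+2\operatorname{Re}\sum_{x,b,b'}\bar Q_{bx}D_{bb'}Q_{b'x}.\tag{4.7}$$

We evaluate (4.7) on $\mathcal G$, where $v$ and $\tau$ vanish. The derivatives of $\tau$ enter through the two sums

$$\sum D_{aa'}\tau_{a'a}\qquad\text{and}\qquad\sum\chi_{xb}\bar\chi_{ab'}D_{bb'}\tau_{ax}.$$

Since $\tau$ is Hermitian, complex conjugation changes the sign of each, so neither contributes.

What is left is $2\operatorname{Re}\sum_eW_e\,\bar\chi'_e$, where the sum is over bonds $e=(x,b')$ and $W_{(x,b')}:=\sum_b\chi_{xb}D_{bb'}$. On $\mathcal G$, the derivatives of $\chi'$ with respect to non-bond entries vanish. So (4.6) and $\chi\chi^\dagger=1$ show that $W_e$ acts on $\bar\chi'_e$ as

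$$\frac{\partial}{\partial\bar Z_e}-\sum_{e'}R_{ee'}\frac{\partial}{\partial Z_{e'}}.$$

A map $u\mapsto Au+B\bar u$ has real trace $2\operatorname{Re}\operatorname{Tr}A$. Hence (4.7) equals $\operatorname{Tr}_{\mathbb R}[(1-R)(1+dv)]$. There are $2d|I|$ bonds and $R$ is antilinear, so $\operatorname{Tr}_{\mathbb R}(1-R)=4d|I|$. ∎

*Proof of Proposition 4.2.* Let $Y_i$ be the coordinates of $Y$ in a real orthonormal basis, with self-adjoint orderings $\hat Y_i$. Put

$$\Xi_N:=N\sum_i\omega_N(\hat Y_i^2)\ge0.$$

Suppose that $\mathcal R=(Y,mY)$, where $m$ is a symmetric matrix of real polynomials with $m\le\delta$ on $K$. Using the ordering $\sum\hat Y_i\hat m_{ij}\hat Y_j$ and Lemma 3.1(1), we get

$$[\mathcal R]_N\le(\delta+o(1))\,\Xi_N+o(1).\tag{4.8}$$

*Step 1: $\Xi_N$ is bounded.* Take $v=0$ and $\tau=\eta Y$. Then $\mathcal R=-2\eta|Y|^2+\eta^2\operatorname{Tr}Y^2\Gamma$. Since $\Gamma$ is bounded on $K$, (4.8) holds with $\delta=-\eta$ once $\eta>0$ is small. As $\omega_N(\mathcal E_0)$ is bounded above, (4.4) gives $\Xi_N=O(1)$.

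*Step 2: the choice of $v$ and $\tau$.* Let

$$k(s):=\sqrt2-(4-2\sqrt2)\,s.$$

This is the tangent at $s=\frac12$ to the convex function $1/(s+\sqrt s)$, and it is positive on $[0,1]$. Thus

$$k(\tfrac12)=2(\sqrt2-1),\qquad 0\le\sqrt s\,k(s)\le1-s\,k(s)\quad\text{for }s\in[0,1].\tag{4.9}$$

With $S:=\mathcal L\mathcal L^*$, define

$$\mathcal V:=\tfrac12\mathcal L^*k(S),\qquad\mathcal T:=\tfrac14\bigl(1-Sk(S)\bigr).$$

These real-linear maps depend polynomially on $\chi$. For $t\in[0,1]$, the choice $v=t\mathcal VY$, $\tau=t\mathcal TY$ gives $\mathcal R=(Y,m(Z,t)Y)$, where $m(Z,t)$ is the quadratic form

$$y\mapsto t^2|\mathcal Vy|^2-2t\bigl(\mathcal Ty,\,y-2t\mathcal L\mathcal Vy\bigr)+2t^3\operatorname{Tr}\bigl[(\mathcal TY)(\mathcal Vy)(\mathcal Vy)^\dagger\bigr]+t^2\operatorname{Tr}\bigl[(\mathcal Ty)^2\Gamma\bigr].$$

On $\mathcal G$ we have $Y=0$ and $\Gamma=4$. Also $\|\chi\|=1$ there, so $0\le S\le1$. Since $1-2\mathcal L\mathcal V=4\mathcal T$, we find on $\mathcal G$

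$$m(Z,t)=\frac{t^2}4\Bigl(Sk(S)^2-\bigl(1-Sk(S)\bigr)^2\Bigr)-\frac{t(1-t)}2\bigl(1-Sk(S)\bigr)\le0,$$

by (4.9). Moreover $m(Z,0)=0$ for all $Z$.

We now replace $t$ by a polynomial cutoff. Choose $c>0$ so that $\varrho:=c(|Y|^2+|Z-\chi|^2)\le1$ on $K$, and let $g:=(1-\varrho)^n$. Then $0\le g\le1$ on $K$ and $g=1$ on $\mathcal G$. As $n\to\infty$, $g$ tends to zero uniformly on $K$ outside any neighborhood of $\mathcal G$. By compactness, for any $\delta>0$ we can pick $n$ with $m(Z,g(Z))\le\delta$ on $K$.

Apply Lemma 4.4 with $v=g\mathcal VY$ and $\tau=g\mathcal TY$. On $\mathcal G$ we have $dv=-2\mathcal V\mathcal L=-S'k(S')$, where $S':=\mathcal L^*\mathcal L$. This does not depend on $n$. Using (4.8) and Step 1, and letting $\delta\downarrow0$, we obtain

$$|I|\Bigl(\liminf_{N\to\infty}\omega_N(\mathcal E_0)+4d\Bigr)\ge\int\operatorname{Tr}_{\mathbb R}\bigl[(1-R)\,S'k(S')\bigr]d\mu.\tag{4.10}$$

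*Step 3: the trace.* We have $S'u=\frac12\Pi(u\chi^\dagger\chi)+\frac12Ru$. By (3.2), $(\chi^\dagger\chi)_{bb'}=\delta_{bb'}$ whenever all neighbors of $b$ lie in $I$. All the maps involved have bounded entries and bounded range. So, at a cost $o(|I|)$ as the cube grows, we may replace $S'$ by $(1+R)/2$.

Odd powers of $R$ are antilinear and have zero real trace, while $\operatorname{Tr}_{\mathbb R}R^2=2\sum|R_{ee'}|^2$. Since $k$ is affine, the trace in (4.10) equals

$$\tfrac12k(\tfrac12)\operatorname{Tr}_{\mathbb R}(1-R^2)+o(|I|)=2(\sqrt2-1)\Bigl(2d|I|-\sum_{e,e'}|R_{ee'}|^2\Bigr)+o(|I|).\tag{4.11}$$

By (4.2), the last sum runs over closed walks $a,b,a',b'$ with weight $w_{\{a,b'\}}w_{\{a',b\}}$. Up to boundary terms, it is made up as follows.

- The walks with $a=a'$ contribute $|I|$, and so do those with $b=b'$.
- The walks with both properties have been counted twice, and contribute $\sum_ew_e^2$.
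- Every other walk goes around a plaquette. Each unordered pair $\{e,e'\}$ of opposite sides contributes $2w_ew_{e'}$.

There are $2d$ bonds and $2d(d-1)$ such pairs per even site, and $\int w_e\,d\mu=\frac1{2d}$. Therefore, as the cube grows,

$$2d-\frac1{|I|}\int\sum|R_{ee'}|^2d\mu\ \longrightarrow\ 2d-2+\int\bigl[2d\,w_e^2-4d(d-1)\,w_ew_{e'}\bigr]d\mu.$$

The limit can be rewritten as

$$1+2d\int\bigl[(2d-3)\,w_e(1-w_e)+(d-1)(w_e-w_{e'})^2\bigr]d\mu.$$

Together with (4.10) and (4.11), this proves (4.1). ∎

We turn to the upper bound. Let $\Lambda$ be a box that is partitioned into cells $\{a_i,b_i\}$, with $a_i$ even, and let $\Omega$ be the product of the singlets on these cells. Put $u_i:=X_{a_ib_i}$, and let $\epsilon_x$ be $+1$ on even sites and $-1$ on odd sites. Let $\gamma_{ij}$, $i\ne j$, be independent boson annihilation operators. The next lemma is a variant of the quantum central limit theorem [22].

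**Lemma 4.5.** *Let $O$ be a monomial in $u_i$, $u_i^\dagger$ and the operators $\sqrt NX_{xy}$ with $x,y$ in distinct cells. Suppose that $O$ commutes with every $n_x$. As $N\to\infty$, $\langle\Omega,O\Omega\rangle$ converges to the vacuum expectation of the monomial obtained by substituting*

$$u_i,\ u_i^\dagger\to1,\qquad\sqrt NX_{xy}\to\epsilon_x\gamma_{ij}^\dagger+\epsilon_y\gamma_{ji}\quad(x\text{ in cell }i,\ y\text{ in cell }j).\tag{4.12}$$

*Proof.* View Fock space as a tensor product over flavors. Let $\phi$ be the one-flavor state that fills the orbitals $p_i:=(c_{a_i}+c_{b_i})/\sqrt2$ and leaves the orbitals $q_i:=(c_{a_i}-c_{b_i})/\sqrt2$ empty. Then $\Omega$ is the normalized projection of $\phi^{\otimes N}$ onto the spin space. In each cell, it is the uniform superposition of all ways to put half of the flavors at $a_i$ and the others at $b_i$.

Restrict this state to $r$ fixed flavors. In each cell, the density matrix connects only configurations with the same number $l$ of flavors at $a_i$. Its entries are $\binom{N-r}{N/2-l}/\binom N{N/2}$, which tend to $2^{-r}$. So $\Omega$ and $\phi^{\otimes N}$ agree in the limit on operators that involve $r$ flavors and commute with every $n_x$.

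Expand each factor of $O$ as a sum over flavors. Every flavor occupies every cell exactly once, so a term vanishes if some flavor appears in exactly one inter-cell factor. By counting powers of $N$, the only terms that survive as $N\to\infty$ are those in which the inter-cell factors are paired by flavor and all other flavors are distinct.

In these terms we may replace $\Omega$ by $\phi^{\otimes N}$, and the expectation factorizes. This gives Wick's rule, with each $u_i$ replaced by its mean $1$. The one-flavor operator in $\sqrt NX_{xy}$ is $(p_i^\dagger+\epsilon_xq_i^\dagger)(p_j+\epsilon_yq_j)$. Only $\epsilon_xq_i^\dagger p_j+\epsilon_yp_i^\dagger q_j$ contributes to its two-point functions in $\phi$, and these are the two-point functions of (4.12). ∎

*Proof of Proposition 4.3.* If a bond $e$ joins cells $i$ and $j$, then (4.12) maps $Nw_e$ to $\xi_{ij}:=z_{ij}^\dagger z_{ij}$, where $z_{ij}:=\gamma_{ij}^\dagger-\gamma_{ji}$. In the vacuum, the $z_{ij}$ for distinct unordered pairs are commuting, independent standard complex Gaussians. So the $\xi_{ij}$ are independent exponential variables of mean one.

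Adjacent cells are joined by $\kappa=1$ bond if they are collinear, and by $\kappa=2$ bonds if they lie side by side. Choose one such bond $e$ for each adjacent pair, and let

$$F:=\prod F_\kappa(Nw_e)$$

in any order, with real polynomials $F_1,F_2$. Our trial vector is $F\Omega$, which lies in the spin space of $\Lambda$. On that space,

$$-\frac N4\sum_{e\subset\Lambda}w_e=-\frac{|\Lambda|}2\Bigl(\frac N4+\frac12\Bigr)+H_0-\frac14\sum_{e\subset\Lambda,\ e\notin M}Nw_e,$$

where

$$H_0:=\frac N4\sum_i\Bigl(1+\frac2N-\frac{u_iu_i^\dagger+u_i^\dagger u_i}2\Bigr).$$

Since $H_0\Omega=0$, we have $\langle F\Omega,H_0F\Omega\rangle=\langle\Omega,F^\dagger[H_0,F]\Omega\rangle$.

By (1.2), $[H_0,\sqrt NX_{xy}]$ is a polynomial in the operators of Lemma 4.5, with coefficients independent of $N$. Setting $u_i=u_i^\dagger=1$ in it gives the commutator of $\sqrt NX_{xy}$ with $\frac12\sum_{i,\alpha}(q_{i\alpha}^\dagger q_{i\alpha}-p_{i\alpha}^\dagger p_{i\alpha})$. Under (4.12), this becomes the commutator with the boson number $\sum\gamma_{ij}^\dagger\gamma_{ij}$.

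On functions of $z=z_{ij}$ applied to the vacuum, $\gamma_{ij}$ and $\gamma_{ji}$ act as $\partial_z$ and $-\partial_{\bar z}$. Hence each adjacent pair contributes, in the limit, the energy

$$\frac{\mathbb E\bigl[2\xi F_\kappa'(\xi)^2-\frac\kappa4\,\xi F_\kappa(\xi)^2\bigr]}{\mathbb E\bigl[F_\kappa(\xi)^2\bigr]},\qquad\xi\text{ exponential of mean one}.$$

Let $F_\kappa$ be a Taylor polynomial of $e^{t\xi/2}$, with $0<t<1$. As its degree grows, this ratio tends to $(t^2/2-\kappa/4)/(1-t)$ by dominated convergence. For $\kappa=1$ and $t=1-1/\sqrt2$, the value is $-1+1/\sqrt2$. For $\kappa=2$ it tends to $-1$ as $t\uparrow1$.

In a large box there are, per cell and up to boundary terms, one pair with $\kappa=1$ and $d-1$ pairs with $\kappa=2$. So the energy per cell, after adding $N/4$, can be brought arbitrarily close to

$$-\frac12-1+\frac1{\sqrt2}-(d-1)=\frac{e_\star}4.$$

Finally, fill the torus with translates of $\Lambda$, up to a fraction of the sites that vanishes as $L\to\infty$. Use the trial vector in each translate, and bound all other terms $-\frac N4w_e$ by zero. ∎

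Together, the two propositions show that states of nearly minimal energy are locally columnar.

**Corollary 4.6.** *Let $F$ be an ordered polynomial in finitely many $w_e$ that vanishes when $w$ is the indicator of any columnar covering. For every $\varepsilon>0$ there are $\delta>0$ and $N_0$ with the following property. If $N\ge N_0$ and $L\ge L_0(N)$, then every symmetric state with $\omega(H)\le E_0+\delta V$ satisfies $|\omega(F)|\le\varepsilon$.*

*Proof.* If not, Proposition 4.3 and (3.1) give a low-energy sequence with $\limsup\omega_N(\mathcal E_0)\le e_\star$ and $|\omega_N(F)|>\varepsilon$. Let $\mu$ be a subsequential limit. Since $d\ge2$, both coefficients in the integrand of (4.1) are positive. So, almost surely, $w$ takes values in $\{0,1\}$ and agrees on opposite sides of every plaquette.

By (3.2), $w$ is then the indicator of a dimer covering. With each dimer, this covering contains all of its translates in the orthogonal directions. Two such slabs with different directions would share a site, so all dimers are parallel and the covering is columnar. Thus $\omega_N(F)\to0$ along the subsequence, a contradiction. ∎

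### 4.3. Good and bad events

It remains to turn an energy cost of order one per site into a probability that is small at all low temperatures.

**Proposition 4.7.** *There are $N_0$ and $C_0$ such that $\mathfrak p\le2\exp(-N^{1/3}/4)$ whenever $N\ge N_0$, $L\ge L_0(N)$ and $\beta\in[C_0N,\infty]$.*

*Proof.* Fix a tiling and let $\mathcal B$ be the product of its projections $\mathcal B_{e,e'}$. Put

$$f(s,t):=(s+t-2st)^2,\qquad\Phi:=\sum_{\{e,e'\}\in\text{tiling}}f(w_e,w_{e'})\ge0.$$

If $s>\frac12\ge t$, then $s+t-2st=\frac12+2(s-\frac12)(\frac12-t)\ge\frac12$. Hence $\Phi\ge V/16$ on the range of $\mathcal B$.

On the other hand, $f(w_e,w_{e'})$ vanishes on all columnar coverings. Given any state, let $\bar\omega$ be its average over the $2^dd!\,V$ symmetries of the torus. The averaging preserves the energy. Since $f\ge0$, the expectation of $\Phi$ in the original state is at most $2^dd!\,V\,\bar\omega(f(w_e,w_{e'}))$. Corollary 4.6 thus provides $\delta>0$ such that, for large $N$ and $L\ge L_0(N)$, all unit vectors satisfy

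$$\langle\varphi,H\varphi\rangle\le E_0+\delta V\quad\Longrightarrow\quad\langle\varphi,\Phi\varphi\rangle\le V/128.\tag{4.13}$$

Let $\lambda:=N^{1/3}$ and $G:=e^{\lambda\Phi}$. We claim that

$$\bigl\|\tfrac12(GHG^{-1}+G^{-1}HG)-H\bigr\|\le CV\lambda^2/N,\tag{4.14}$$

with $C$ depending only on $d$.

The terms $w_e$ with $e\in M$ commute with $G$. A bond $\{x,y\}\notin M$ meets two cells. The operators $X_{xy}$ and $X_{yx}$ transform with spin ½ under the $\mathfrak{su}(2)$ algebra of each of these cells, and commute with those of the other cells. So $w_{\{x,y\}}$ is a sum of nine components, each of which shifts the two cell spins by fixed amounts in $\{-1,0,1\}$. The components are Fourier coefficients of $w_{\{x,y\}}$ under conjugation by unitaries, so each has norm at most 2.

By (1.3), such a shift changes $\Phi$ by a function $\Delta$ of the cell spins with $|\Delta|=O(1/N)$. In the difference (4.14), the component is multiplied by $\cosh(\lambda\Delta)-1=O(\lambda^2/N^2)$. Multiplying by $N/4$ and summing over bonds proves the claim.

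Now let $\psi$ be a normalized eigenvector of $H$ with eigenvalue $E\le E_0+\delta V/2$, and put $\varphi:=G\psi$. Then $GHG^{-1}\varphi=E\varphi$. Take the real part of the inner product with $\varphi$ and use (4.14). For large $N$ this gives

$$\langle\varphi,H\varphi\rangle\le(E_0+\delta V)\|\varphi\|^2.$$

By (4.13) and Markov's inequality, at least half of $\|\varphi\|^2$ comes from the spectral subspace $\{\Phi\le V/64\}$. Therefore $\|\varphi\|^2\le2e^{\lambda V/32}$, and

$$\langle\psi,\mathcal B\psi\rangle\le e^{-\lambda V/8}\|\varphi\|^2\le2e^{-\lambda V/16}.$$

There are at most $2^{NV}$ other eigenvectors, each of Gibbs weight at most $e^{-\beta\delta V/2}$. For $\beta\ge2N/\delta$, their total weight is at most $(2/e)^{NV}\le e^{-\lambda V/16}$. Thus $\langle\mathcal B\rangle\le3e^{-\lambda V/16}$. Raising this to the power $4/V$ finishes the proof. ∎

## 5. Proofs of main results

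*Proof of Theorem 2.1.* The upper bound is Proposition 4.3, because $\frac d4+\frac{e_\star}8=-\frac{d+1-\sqrt2}4$. If the lower bound failed, the Gibbs states at $\beta=\infty$ would give a low-energy sequence with $\liminf\omega_N(\mathcal E_0)<e_\star$. This contradicts Proposition 4.2. ∎

*Proof of Theorem 2.2.* We first use a Peierls argument to show that, for all $e,e'\in M$,

$$\langle(\sigma_e-\sigma_{e'})^2\rangle\le C\mathfrak p\tag{5.1}$$

once $\mathfrak p$ is small, with $C=C(d)$. By a union bound over $d$ steps, it suffices to treat cells that lie on a common coordinate line. Fix a coordinate plane of cells containing this line; it is a two-dimensional torus.

The edges dual to the bad blocks in this plane decompose into self-avoiding circuits. If $\sigma_e\ne\sigma_{e'}$, then one of these circuits surrounds $e$ or $e'$, or has length at least $L/2$. There are at most $Cn^23^n$ such circuits of length $n$. At least $n/4$ of the blocks crossed by a given circuit belong to a single tiling. By Lemma 4.1, they are all bad with probability at most $\mathfrak p^{n/4}$. Summing over $n\ge4$ gives (5.1).

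Next, the Gibbs variational principle gives $\langle H\rangle\le E_0+NV(\log2)/\beta$. So Corollary 4.6 applies to the Gibbs state when $\beta\ge C_0N$ and $C_0$ is large. For any $\eta>0$, we can thus make the expectations of

$$\sum_{y\sim0}w_{\{0,y\}}-1,\qquad w_e(1-w_e),\qquad w_e^2(1-w_e)^2,\qquad w_{e'}w_e\quad(e\ne e'\text{ sharing a site})\tag{5.2}$$

smaller than $\eta$ in absolute value. By symmetry, the first of these gives $|\langle w_e\rangle-\frac1{2d}|\le\eta$.

We have $|w_e-\sigma_e|\le2|w_e(1-w_e)|$. Combining this with (5.1) and Proposition 4.7, we get for large $N$

$$\langle(w_e-w_{e''})^2\rangle^{1/2}\le5\sqrt\eta\qquad\text{for all }e,e''\in M.\tag{5.3}$$

By symmetry, this holds for every columnar covering.

Given two bonds $e$ and $e'$, choose a bond $e''$ in the covering of $e$ that contains an endpoint of $e'$. By (5.3) and the Cauchy–Schwarz inequality,

$$|\langle w_{e'}w_e\rangle-\langle w_{e'}w_{e''}\rangle|\le10\sqrt\eta.$$

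If $e$ and $e'$ lie in the same covering, then $e''=e'$, and $\langle w_{e'}^2\rangle$ is within $2\eta$ of $\frac1{2d}$. Otherwise $|\langle w_{e'}w_{e''}\rangle|\le\eta$ by (5.2). It remains to take $\eta$ small. ∎

*Proof of Theorem 2.3.* Let $\omega$ be a limit point of the torus states as $L\to\infty$. It is a translation-invariant equilibrium state, and it obeys the bounds of Theorem 2.2 with any prescribed $\varepsilon'$.

Decompose $\omega$ into states that are ergodic under the translations preserving $M$. Almost all components are equilibrium states; see [23, Sections 4.3 and 6.2]. These translations act transitively on $M$, so in each component the $w_e$ with $e\in M$ have a common expectation $m\ge0$.

The mean of $m$ is $\omega(w_e)$. By ergodicity, the mean of $m^2$ is the spatial average of $\omega(w_ew_{e'})$ over $e'\in M$. Hence some component $\omega^M$ has

$$m\ge\frac{1-2d\varepsilon'}{1+2d\varepsilon'}.$$

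By Lemma 3.1(1), $\sum_{y\sim x}w_{\{x,y\}}\le1+o(1)$ as $N\to\infty$. Every bond outside $M$ shares a site with a bond of $M$, so its expectation is at most $1-m+o(1)$. Taking $\varepsilon'$ small and $N$ large gives the claim for $M$. The other coverings are obtained by lattice symmetries. ∎

## 6. Concluding remarks

### 6.1. The range of parameters

The proof uses compactness and gives no numerical value for $N_0$, whereas the simulations [5] indicate dimerization on the square lattice from $N=6$ on. The condition $\beta\ge C_0N$ comes only from bounding the number of states by $2^{NV}$. A single singlet can be excited in $N^2-1$ ways at an energy cost of order one, so we expect $\beta\ge C\log N$ to be enough. We have not proved this.

### 6.2. Other representations

Read and Sachdev also studied the model with the fundamental representation on one sublattice and its conjugate on the other. Its large-$N$ limit is a quantum dimer model with no remaining small parameter. Our Gaussian calculation does not apply to it.

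### 6.3. Correlation decay

We have not shown that the states $\omega^M$ exhaust the periodic equilibrium states, that they have a spectral gap, or that their spin correlations decay exponentially. All three are expected. At the Gaussian level, each plaquette carrying two dimers has a zero mode, which is visible in the limit $t\uparrow1$ in the proof of Proposition 4.3. A proof of a gap would therefore have to go beyond the order computed here.
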